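\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcoro}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\term}[1]{{\bf #1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathrm{T}^1}
\newcommand{\dG}{d_{\mathrm{G}}}
\newcommand{\dT}{d_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{The number of surgeries between two Anosov flows}
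\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given two transitive Anosov flows with orientable foliations on closed 3-manifolds, we determine, up to a universal additive constant, the least number of periodic orbits on which Goodman--Fried surgery turns one into the other. It is a Dehn surgery distance between the underlying framed manifolds. In particular it is finite, so that every such flow has a genus-one Birkhoff section, and the least number of boundary orbits of such a section is topological up to a bounded error.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main statement}

All 3-manifolds below are closed, connected and oriented. Anosov flows are smooth and have orientable stable and unstable foliations, and orbit equivalences preserve orientation.

A \term{Goodman--Fried surgery} on a periodic orbit turns a transitive Anosov flow into another one, and the two are orbit equivalent once one orbit is removed from each~\cite{Goo,Fri,Sha}. The \term{Ghys distance} $\dG(\phi,\psi)$ is the least number of orbits on which one must operate to turn $\phi$ into a flow orbit equivalent to~$\psi$. It is the path metric of the \term{Ghys graph} of~\cite{DS}, taken here with orientations.

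This distance has a counterpart without dynamics. A \term{framed manifold} is a 3-manifold with a homotopy class of positive frame fields $(X,e_1,e_2)$. Choose a representative, and an annulus transverse to~$X$ and fibred by closed orbits of~$e_1$. Cut along the annulus, and glue back by a power of a Dehn twist that rotates these orbits. The directions of $X$ and~$e_1$ survive and frame the new manifold. We call this a \term{twist}; topologically it is a $1/n$ surgery on one knot, relative to the annulus. Let $\dT$ be the least number of twists between two framed manifolds.

An Anosov flow frames its manifold by its generator and its stable and unstable directions. By \cite[Corollary~8]{BM}, an orbit equivalence is approximated by diffeomorphisms that almost preserve the weak stable and unstable plane fields. Hence this framed manifold, and with it $\dT(\phi,\psi)$, depends only on the orbit equivalence classes. Our main result is

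\begin{introtheorem}\label{T:Main}
There is a universal constant $C$ such that any two transitive Anosov flows $\phi,\psi$ satisfy
\[\dT(\phi,\psi)\ \le\ \dG(\phi,\psi)\ \le\ \dT(\phi,\psi)+C\ <\ \infty .\]
Moreover, every framed manifold is at most two twists away from that of a transitive Anosov flow.
\end{introtheorem}

Thus the Ghys graph is, up to a bounded additive error, the surgery graph of all framed 3-manifolds.

The difficulty is that a twist may use any knot, whereas the knot types of periodic orbits are imposed by the flow. An intermediate operation is Tsang's horizontal Goodman surgery~\cite{Ts1}. We use it along Legendrian links transverse to the flow, as in~\cite{Sal}; the definitions are in Section~\ref{S:Goodman}. The following theorem is what allows us to count periodic orbits.

\begin{introtheorem}\label{T:Three}
Let $\phi$ be a transitive Anosov flow, and let $\Lambda$ be a $k$-component link, transverse to~$\phi$ and Legendrian for a supporting contact structure. Then every flow $\phi_\Lambda$ obtained by horizontal Goodman surgery on~$\Lambda$ is transitive and satisfies $\dG(\phi,\phi_\Lambda)\le k+2$.
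\end{introtheorem}

\subsection{Motivation and corollaries}

Two flows are \term{almost equivalent} if they become orbit equivalent after finitely many periodic orbits are removed. The Christy--Fried--Ghys conjecture predicts that this always happens for the flows considered here. Equivalently, each of them should have a genus-one \term{Birkhoff section}: a surface bounded by periodic orbits, with embedded interior transverse to the flow, that meets all orbits in bounded time.

The conjecture was proved for suspensions by Minakawa (see~\cite{DS}), for geodesic flows of surfaces by Fried~\cite{Fri}, and for geodesic flows of orbifolds of small type by Dehornoy~\cite{Deh}. Tsang treated flows with a return map of Penner type and flows on graph manifolds~\cite{Ts2,Ts3}. Barthelm\'e, Salmoiraghi and Tsang~\cite{BST} connect every flow to a suspension, at the price of a second operation called bicontact padding.

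Much less was known about distances. Dehornoy and Shannon~\cite{DS} showed that multiplying a positive monodromy by an elementary matrix costs at most three orbits, and asked for a large-scale description of the Ghys graph. Tsang~\cite{Ts1} proved that $\phi_\Lambda$ is almost equivalent to~$\phi$, and pointed out that his proof gives no control on the number of orbits. Theorem~\ref{T:Three} supplies this control, and Theorem~\ref{T:Main} supplies the description.

\begin{introcoro}\label{C:Genus}
Every transitive Anosov flow $\phi$ has a genus-one Birkhoff section. The least number of boundary orbits of such a section lies between $\dT(\phi,\mathcal S)$ and $\dT(\phi,\mathcal S)+C$, where $\mathcal S$ is the set of suspension Anosov flows. For the geodesic flow of an orientable hyperbolic orbifold of genus~$g$ with $n$ conic points, it is at most $4g+n+C'$, with $C'$ universal.
\end{introcoro}

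\begin{introcoro}\label{C:Geometry}
Two transitive Anosov flows with homotopic framings on the same manifold differ by surgery on at most $C$ periodic orbits. The Ghys graph contains a quasi-isometric copy of~$\NN^r$ for every~$r$, so it is not Gromov hyperbolic.
\end{introcoro}

\begin{remark}
We do not compute $C$. We also do not control the signs or the multiplicities of the boundary components, so Dehornoy's question on sections with negative boundary~\cite{Deh} is not addressed.
\end{remark}

Several ideas come from earlier work. Shearing along transverse annuli to create hyperbolicity goes back to \cite{HT,Goo}, and its contact versions to~\cite{FH,Sal}. In~\cite{Ts1}, several surgeries first make the curve \emph{homotopic} to a periodic orbit, and each self-crossing of the homotopy costs further orbits. We follow this plan, but obtain an \emph{isotopy} after a \emph{single} surgery. The repairs of Section~\ref{S:Repairs} use surgery to add rotation to a plane field, as bicontact padding does in another way. Homotopies of bounded width are due to Calder and Siegel~\cite{CS}; see also~\cite{SW}.

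\subsection{Organisation of the paper}

Section~\ref{S:Prelim} introduces flags, which are our representatives of framings, and gives a criterion for a twisted flow to be Anosov. Section~\ref{S:Polygons} proves Theorem~\ref{T:Three}. Section~\ref{S:Barriers} introduces \emph{barriers}, which turn a contact flag into an Anosov flow by one twist. Section~\ref{S:Repairs} introduces \emph{repairs}, which make a flag contact by one twist. Section~\ref{S:General} combines these tools. The costs are as follows.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Operation & Periodic orbits used & Section\\ \hline
horizontal surgery on $k$ knots & $k+2$ & \ref{S:Polygons}\\ \hline
change of barrier & $18$ & \ref{S:Barriers}\\ \hline
$m$ elementary steps, including $k$ twists & $k+140(m+2)$ & \ref{S:Repairs}\\ \hline
arbitrary homotopy of framings & bounded & \ref{S:General}\\ \hline
\end{tabular}
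\end{table}

\section{Preliminaries: flags and twists}\label{S:Prelim}

We use structural stability, shadowing and the inclination lemma freely~\cite{FiH}. In particular, all flows in a path of Anosov flows are orbit equivalent. From now on $C$ denotes a constant that may change from line to line.

\subsection{Flags}

A \term{flag} $F=(X,\xi)$ on $M$ is a nonsingular vector field~$X$, up to a positive factor, together with a cooriented plane field $\xi=\ker\alpha$ containing it. Given a metric, flags are the same as positive orthonormal frame fields. The bundle $N=TM/\RR X$ is oriented. Put $\beta=\mathcal L_X\alpha$. The flag is \term{contact} if $\alpha\wedge\beta>0$ on~$N$. Everything we prove about contact flags also applies to \emph{negative} ones, where $\alpha\wedge\beta<0$, by reversing the orientation of~$M$.

Let $F$ be contact, and write $\mathcal L_X\beta=p\alpha+q\beta$. If $v$ is a flow-invariant section of~$N$ along an orbit, the \term{Jacobi field} $y=\alpha(v)$ satisfies
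\[y'=\beta(v),\qquad y''=py+qy'.\]
Replacing $\alpha$ by $\alpha/h$, with $h>0$, replaces $p$ by
\begin{equation}\label{E:Rescale}
Lh/h,\qquad\text{where } Lh=ph+qh'-h''.
\end{equation}
Two points of an orbit are \term{conjugate} if a nonzero Jacobi field vanishes at both. By Sturm's theorem, a segment carrying a nowhere vanishing Jacobi field has no conjugate points.

An arc $c$ is \term{positive} if $\alpha(c')=0$ and $\beta(c')>0$. Near a positive arc or knot there is a \term{normal chart} $(\theta,s,z)$ with $X=\partial_z$ and $\xi=\ker(ds+z\,d\theta)$. In it the positive arcs are the curves $s=g(\theta)$, $z=-g'(\theta)$. So any point of a positive arc can be moved slightly in any direction by a perturbation among positive arcs.

A path is \term{weakly positive} if it is made of positive arcs, at least one, and of orbit segments run in either direction. In a local orbit space it is a piecewise smooth curve whose corners are the orbit segments. Rounding each corner with a monotonically turning tangent gives a nearby positive arc, and the endpoints can be kept. In the same way, a continuous family of embedded weakly positive links gives an isotopy of positive links.

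\subsection{Twists}\label{S:Twists}

An \term{annulus} is an embedded copy of $\RR/\ZZ\times[-1,1]$ transverse to~$X$. Its coordinates are $(\theta,s)$, and we call $s$ the height. Fix a smooth function $\tau_0$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\tau_0'>0$ in between and $\tau_0'/\min(\tau_0,1-\tau_0)\to\infty$ at~$\pm1$.

The twist of \term{order} $n\ge1$ and \term{width} $\eps\le1$ glues the point $(\theta,s)$ of the incoming side of the annulus to the point $(\theta+\tau(s),s)$ of the outgoing side, where $\tau(s)=n\tau_0(s/\eps)$. Its \term{strength} is $n/\eps$. Put $\Delta=\min(\tau,n-\tau,1)$. A smooth function on the annulus differs by $O(\Delta)$ at two glued points. Also, for every~$\Gamma$,
\begin{equation}\label{E:Steep}
\tau'\ge\Gamma\Delta\quad\text{once the strength is large enough.}
\end{equation}

The annulus is \term{Legendrian} if $\alpha(\partial_\theta)=0<\alpha(\partial_s)$ and $(\partial_\theta,\partial_s)$ is a negative basis of~$N$. It is \term{transverse} if $\alpha(\partial_\theta)>0$ and this basis is positive. In the second case $\xi$ can be rotated about~$X$ until it contains~$\partial_\theta$. Both kinds therefore define twists of framed manifolds. They have opposite signs, and every twist is of one of these kinds for a suitable flag.

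Twists also act on contact flags. A Legendrian annulus is the set $\{z=0,\ |s|\le1\}$ in a normal chart. The twist lifts to a diffeomorphism of neighbourhoods of it that preserves the flag. Gluing by this lift gives a smooth contact flag.

For a transverse annulus we allow the flag to be \term{broken}. This means that it is smooth and contact up to each side, has $\alpha(\partial_\theta)>0$ on both sides, and is smooth across the annulus outside a compact subset of its interior. In a flow box, $\xi$ is spanned by $X$ and $\partial_s+m\partial_\theta$, and the contact condition is $Xm<0$. Let $m^-$ and $m^+$ be the incoming and outgoing slopes. After twisting, the slope jumps downwards provided that
\begin{equation}\label{E:Jump}
m^-(\theta,s)+\tau'(s)\ \ge\ m^+(\theta+\tau(s),s).
\end{equation}
By \eqref{E:Steep}, this holds for all large strengths if the flag is unbroken, and for width~$1$ and large order in general. Smoothing $m$ along the orbits, in an arbitrarily thin \term{smoothing box}, then gives a contact flag. In both cases we call the result the \term{twisted flag}.

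The possible smoothings form a convex set. Moreover,
\begin{equation}\label{E:Gray}
\text{contact flags joined by a path of contact flags with the same $X$ are isotopic.}
\end{equation}
Indeed $\dot\alpha(X)=0$ along such a path, so the vector field of Gray's theorem is parallel to~$X$. Thus the choice of smoothing does not matter.

\subsection{A criterion for hyperbolicity}

\begin{lemma}\label{L:Criterion}
Let $(X,\ker\alpha)$ be a contact flag with $p>0$. Let $A_1,\dots,A_k$ be disjoint annuli, each either Legendrian, or transverse with $\beta(\partial_\theta)=0$. If all strengths exceed a constant, locally uniform in the data, then the twisted flow is Anosov. One has $yy'>0$ on its unstable direction and $yy'<0$ on its stable direction.

If $A_1$ is Legendrian and has width~$1$, the same holds when $\alpha$ is continuous, smooth up to each side of~$A_1$, and smooth outside a compact subset $Z$ of the interior of~$A_1$.
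\end{lemma}

\begin{proof}
Take disjoint flow boxes $A_i\times[-t_0,t_0]$. Follow a nonzero Jacobi field in the cone $y\ge0$, $y'\ge0$, and put $u=y'/y$. Away from the annuli $u'=p+qu-u^2$. So the field stays in the cone, $y$ increases, and $1/C\le u\le C$ after a time $t_0$ without crossing an annulus.

The differential of the twist is $v\mapsto v+\tau'\,ds(v)\,\partial_\theta$. At a Legendrian annulus it acts by
\[y\mapsto ay,\qquad u\mapsto bu+\kappa,\]
and at a transverse annulus by
\[y'\mapsto ay',\qquad y\mapsto by+\kappa y'.\]
Here $a,b\ge(1+C\Delta)^{-1}$ and $\kappa\ge\tau'/C-C\Delta-C\mathbf 1_Z$. By \eqref{E:Steep}, and since $\tau'\to\infty$ on~$Z$, we may assume $\kappa\ge\Gamma\Delta$ with $\Gamma$ as large as we wish. So the cone is preserved.

During the time $t_0$ that follows a Legendrian annulus, $y$ is multiplied by at least $1+\kappa/C$, which compensates for~$a$. At a transverse annulus $y$ is multiplied by $b+\kappa u$, which is at least $1$ since $u\ge1/C$. Thus $y$ does not decrease across a box, and it grows at a definite rate between boxes.

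The symmetric statement holds in negative time for the cone $yy'\le0$. By the cone criterion the induced flow on $N$ is hyperbolic, and therefore the flow is Anosov~\cite{Doe}.
\end{proof}

\subsection{Surgeries on Anosov flows}\label{S:Goodman}

A contact flag $(X,\xi)$ \term{supports} an Anosov flow if $X$ generates the flow and $\xi$ is transverse to both weak foliations. Every Anosov flow has positive and negative supporting flags~\cite{Mit,ET}. They represent its framing.

\begin{lemma}\label{L:Support}
A supporting flag has a defining form with $p>0$.
\end{lemma}

\begin{proof}
Along each orbit the stable and unstable directions give positive Jacobi fields, which decay exponentially in opposite time directions. The Green function of $L$ built from them is positive and decays exponentially. So $Lh=1$ has a positive solution with $h,h',h''$ continuous on~$M$. Mollify in flow boxes to get a smooth $h>0$ with $Lh>0$, and apply~\eqref{E:Rescale}.
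\end{proof}

Let $\Lambda$ be a Legendrian link transverse to~$X$, oriented so as to be positive, with an order attached to each component. Twist along Legendrian annuli with core~$\Lambda$, using small widths. By Lemmas \ref{L:Criterion} and~\ref{L:Support}, the result is an Anosov flow $\phi_\Lambda$, supported by the twisted flag. This is the \term{horizontal Goodman surgery} on~$\Lambda$. By structural stability it depends only on the orders and on the isotopy class of $\Lambda$ among positive links.

A periodic orbit $\gamma$ of period~$P$ is a Legendrian knot. It has a \term{jet chart} $(t,w,z)$, with $t\in\RR/P\ZZ$, in which $\gamma=\{w=z=0\}$ and
\[\xi=\ker(dw-z\,dt),\qquad X=\partial_t+z\,\partial_w+f(t,w,z)\,\partial_z .\]
The 1-jet of a function $w(t)$ is positive where $w''>f$, and is an orbit where $w''=f$. Since $\gamma$ is hyperbolic, for each function $\kappa(t)>0$ of small integral the equation $w''=f+\kappa$ has a unique small periodic solution. We call its 1-jet a \term{Goodman curve} of~$\gamma$. All Goodman curves of $\gamma$ are isotopic among positive knots near~$\gamma$.

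Twisting along a Goodman curve is Goodman's original surgery, and the two kinds of supporting flags give the two signs. For transitive flows, Shannon proved that its result is orbit equivalent to that of Fried's surgery on~$\gamma$; see \cite{Sha} and \cite[Theorem~4.18]{Ts1}. In particular the result is transitive. It also follows that a Goodman--Fried surgery is a twist of the framed manifold, so that
\begin{equation}\label{E:Lower}
\dT\le\dG .
\end{equation}

\section{Polygons and horizontal surgeries}\label{S:Polygons}

Let $\phi$ and $\Lambda$ be as in Theorem~\ref{T:Three}, and choose $\alpha$ with $p>0$. Let $A$ be a union of Legendrian annuli with core $\Lambda=\{s=0\}$, such that $\alpha(\partial_s)=1$ along~$\Lambda$. Write $A(r)=\{|s|\le r\}$. The weak foliations cut $A$ in \emph{stable} and \emph{unstable arcs}, which are transverse to the circles of constant height. After a small isotopy, $\Lambda$ misses some periodic orbit~$\Omega$ and some orbit $\Omega'$ homoclinic to~$\Omega$.

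\subsection{Orbits avoiding a thin annulus}

\begin{lemma}\label{L:Avoid}
For every $\eta>0$ there is $T$ such that, for all small~$r$, every arc of $\Lambda$ of length $\eta r$ contains a point of $W^s(\Omega)$ whose orbit avoids $A(r)$ at all times $t\ge T$.
\end{lemma}

\begin{proof}
Projecting along weak stable leaves changes lengths by a bounded factor and moves forward orbits by $O(r)$. So it suffices to treat an arc in a strong unstable leaf.

Fix a time $T_1$. During this time, an unstable arc shorter than some $l_0>0$ crosses $A$ at most $m$ times, with $m=O(T_1)$. The points that hit $A(r)$ at a given crossing form an interval of initial length at most~$Cr$. Choose $T_1$ so large that unstable lengths are multiplied by at least $4(m+1)$.

An arc of length $l\in[2mCr,l_0]$ then has a subarc of length $l/(2m+2)$ that avoids $A(r)$ during the time~$T_1$, and whose image has length at least~$2l$. The given arc reaches length $2mCr$ after a time $T$ independent of~$r$. Iterating from then on, we find a subarc that avoids $A(r)$ until it has length~$l_0$.

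It remains to see that every unstable arc $I$ of length $l_0$ has an interior point in $W^s(\Omega)$ whose forward orbit misses~$\Lambda$. By compactness, such a point can then be chosen to miss $A(r_0)$, with $r_0>0$ independent of~$I$.

Since $\phi$ is transitive, the interior of $I$ contains a point $x\in W^s(\Omega)$. Its forward orbit meets $\Lambda$ finitely many times. By the inclination lemma there are points $x'\ne x$ of~$I$, arbitrarily close to~$x$, whose orbits follow that of~$x$, then~$\Omega$, then~$\Omega'$, and converge to~$\Omega$. They can meet $\Lambda$ only near the places where the orbit of $x$ does. There they lie on the same unstable arc of $A$ as that orbit, so they miss~$\Lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Three}}

We shall find an orbit $\gamma$ such that, after a surgery of order one on~$\gamma$, the link $\Lambda$ is isotopic to a union of Goodman curves.

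\subsubsection{Choice of the triangles}

Along $\Lambda$, let $e_u$ and $e_s$ be tangent to the unstable and stable arcs, with $\alpha(e_u)=\alpha(e_s)=1$. Then $e_u-e_s$ is positively tangent to~$\Lambda$, and we take it as unit of length. A short arc $[v_i,v_{i+1}]$ of $\Lambda$ is the base of a \term{triangle} in $\{s\ge0\}$. Its \emph{unstable side} starts from~$v_i$ and its \emph{stable side} starts from~$v_{i+1}$. Its height is nearly the length of its base.

We claim that, after an isotopy, $\Lambda$ can be subdivided into arbitrarily short arcs so that
\begin{equation}\label{E:Separation}
\begin{minipage}{.82\textwidth}
no stable side meets a triangle in positive time, and no unstable side meets a triangle in negative time.
\end{minipage}
\end{equation}

Suppose that $x$ and $x'=\phi^t(x)$ lie on~$\Lambda$, with $t>0$. The differential of the transition map of $A$ from $x$ to $x'$ is $e_u\mapsto\lambda e_u$, $e_s\mapsto\mu e_s$. Since $p>0$ and return times are bounded below, we have $\lambda,\mu^{-1}\ge\lambda_0$ for a uniform $\lambda_0\in(1,2)$. In particular such pairs are isolated, so only finitely many have $t$ below a given bound.

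Put $\rho=(\lambda_0-1)/4$, and take $\eta\ll\rho$. Then take $T$ large, and finally $r$ small. Centre an arc of length $2r$ at each point $x$ or $x'$ of a pair with $t\le T+1$. Cut the rest of $\Lambda$ into arcs with lengths between $\rho r/2$ and~$\rho r$.

A return of a stable side within time $T$ can only occur near one of these pairs. Use linear coordinates $ae_u+be_s$ on $A$ at $x$ and at~$x'$. The points of the stable sides near $x$ satisfy $|a|\ge r$ and $|b|\le|a|+\rho r$. To first order their images $(a',b')$ satisfy
\[|a'|\ge\lambda_0r,\qquad |a'+b'|\ge(\lambda_0-1)|a|-\rho r\ge3\rho|a| .\]
The first inequality keeps them off the large triangle at~$x'$, where $|a'|\le r$. The second keeps them off the small triangles, where $0\le a'+b'\le\rho r$. Unstable sides are symmetric. These conclusions survive the nonlinear errors as $r\to0$. They also survive moving the vertices by $O(\eta r)$, with $\eta$ independent of~$T$.

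For returns after time $T$, apply Lemma~\ref{L:Avoid} in both time directions, with $Cr$ and $\eta/C$ in place of $r$ and~$\eta$. This is what fixes~$T$. Within $\eta r$ of each vertex we get a point of $W^s(\Omega)$ avoiding $A(Cr)$ after time $T-1$, and a point of $W^u(\Omega)$ avoiding it before time $1-T$. Move the vertex to the intersection of the stable arc of the first point with the unstable arc of the second. The two sides issued from it follow these orbits within a distance $O(r)$. For $C$ large they miss all triangles at times beyond~$T$.

The new vertices lie on a graph $s=g(\theta)$, constant near each of them, with $g=O(\eta r)$ and $g'=O(\eta/\rho)$. Replace $\Lambda$ by the positive link over this graph. Replace $A$ by the union of the positive curves over its translates, with height $s-g(\theta)$. This only moves $A$ slightly along the flow, and now \eqref{E:Separation} holds. The vertices are homoclinic to~$\Omega$, and $\alpha(\partial_s)=1+O(r)$ at each of them.

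\subsubsection{Choice of the orbit}

The half-orbits in \eqref{E:Separation} accumulate only on~$\Omega$. So, once they have left~$A$, they stay at a positive distance from the triangles.

Let $\gamma$ be a periodic orbit that shadows the orbits of all the vertices in turn, once each, making $J$ turns around $\Omega$ in between. As $J\to\infty$, it crosses $A$ arbitrarily close to each vertex. The times between these crossings tend to infinity, and its other crossings stay at a definite distance from the triangles. Perturb $A$, by an amount tending to~$0$, so that the vertices lie on~$\gamma$. Let $P$ be the period of~$\gamma$.

\subsubsection{From polygons to periodic orbits}\label{S:Poly}

For heights $s,s'\in(0,4r]$, there is a unique orbit segment $O_i(s,s')$ that starts on $A$ near $v_i$ at height~$s$, follows $\gamma$ once around, and ends near $v_i$ at height~$s'$. This follows from the inclination lemma. As $J\to\infty$, its initial point converges to the point of height~$s$ on the stable arc of~$v_i$. Its final point converges to the point of height~$s'$ on the unstable arc of~$v_i$. The convergence is $C^1$ in $(s,s')$. At time~$t$, the distance from the segment to $\gamma$ is at most
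\begin{equation}\label{E:Shadow}
C\max(s,s')\,\big(e^{-t/C}+e^{-(P-t)/C}\big).
\end{equation}

Choose a height $s_i$ in each triangle, where the $i$-th triangle has base $[v_i,v_{i+1}]$ and indices are cyclic on each component of~$\Lambda$. The corresponding \term{polygon} consists of the segments $O_i(s_{i-1},s_i)$ and of \emph{edges} in~$A$. The $i$-th edge runs at height~$s_i$ from the end of $O_i$ to the start of~$O_{i+1}$. Let $l_i$ be its signed length. When all $l_i$ are positive, the polygon is a union of $k$ closed weakly positive paths.

As $J\to\infty$, the function $l_i$ converges in $C^1$ to the width of the $i$-th triangle at height~$s_i$. This width has negative derivative and vanishes at the apex. So for large $J$ there are heights $(s_i^*)$, close to those of the apexes, at which all the $l_i$ vanish. Let $s_0>0$ be small, and move linearly from $(s_0,\dots,s_0)$ to~$(s_i^*)$. Every $l_i$ decreases along this path and is positive before the end. The ratios $s_i/s_j$ are bounded independently of $J$ and~$s_0$.

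All these polygons are embedded when $J$ is large. It is enough to check that the interior of an orbit segment misses the closed edges, because if two segments overlap then one contains an endpoint of the other. Fix a large time~$t_1$. For $t\le t_1$ and for $t\ge P-t_1$, the check is~\eqref{E:Separation}. In between, \eqref{E:Shadow} shows that the segment approaches the triangles only near their vertices. It does so at heights at most $Ce^{-t_1/C}\max s_j$, which is less than $\min s_j$.

At the end of the path the edges are points. The polygon is then a union of distinct periodic orbits $\gamma_1,\dots,\gamma_k$. Take jet charts around them in which the circles of $A$ are lines $(t,w)=\mathrm{const}$. Shortly before the end, each component solves $w''=f+\kappa$, where $\kappa$ is a sum of small positive Dirac masses. After rounding it is a Goodman curve. We now fix~$J$.

\subsubsection{Crossing the surgery annulus}\label{S:Slide}

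The times between the vertices along $\gamma$ are long. So we can multiply $\alpha$ by a function that is close to $1$ and varies slowly along~$\gamma$, to get $\alpha(\partial_s)=1$ at the vertices while keeping $p>0$ on~$\gamma$.

Near $\gamma$, choose a foliation by positive arcs that contains the circles of $A$ near the vertices. On its leaf space choose coordinates $(t,w)$ such that, along~$\gamma$, we have $w=0$, $dw=\alpha$, and $t$ is the time. We also require that near~$v_i$ the annulus be $\{t=t_i\}$, with $w=s$. This defines a jet chart. Put $f_0(t,w)=f(t,w,0)$. Then $\partial_wf_0(t,0)=p>0$, so $f_0$ has the sign of~$w$.

Choose $1\gg s_0\gg c\gg\kappa>0$. The set $A_b=\{z=0,\ -2c\le w\le-c\}$ is a Legendrian annulus, and its core $b$ is a Goodman curve of~$\gamma$. The polygons of Section~\ref{S:Poly} form a compact family disjoint from~$\gamma$, so they miss~$A_b$.

Let $\phi_b$ be given by a twist of order one along~$A_b$. The flow crosses $A_b$ towards negative~$z$. So the twist glues $(t,w,0^+)$ to $(t+\tau(w),w,0^-)$, where $\tau$ increases from $0$ to~$P$.

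Let $\Lambda_0$ be the level $s=-3c$ of~$A$. It is isotopic to $\Lambda$ and misses~$A_b$. We show that, in~$\phi_b$, it is isotopic to the polygon with heights $(s_0,\dots,s_0)$. During the isotopy the link is a level $s$ of~$A$, except that the middle of each line $\{t=t_i,\ w=s\}$ is replaced by the 1-jet of a function. The interiors of these jets will always lie in $\{w<s\}$, so they miss the rest of the link.

First let $w_*$ go from $-3c$ to $-c/2$. Put $\ell=\tau(w_*)/2$ and $s=w_*+\kappa\ell^2/2$. At $t_i$ insert the jet of
\[w_*+\tfrac\kappa2(t-t_i-\ell)^2\quad(t_i\le t\le t_i+\ell),\]
followed by the jet of
\[w_*+\tfrac\kappa2(t-t_i+\ell)^2\quad(t_i-\ell\le t\le t_i).\]
The twist glues the end of the first to the start of the second. Both are positive, since $f<0<\kappa$ along them. The coordinate $z$ increases along each inserted arc, and the arcs for different $i$ are distinct translates in~$t$. So the link is embedded. At the end $\ell=P/2$, and each inserted arc is a single parabola over $[t_i,t_i+P]$, lying in $\{w>-c\}$.

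From now on the inserted arcs are the jets of the small solutions of
\[w''=G:=\kappa+\nu_1(f-f_0)+\nu_2f_0,\qquad w(t_i)=w(t_i+P)=s,\]
starting from $\nu_1=\nu_2=0$. The linearised equation $w''=\nu_1qw'+\nu_2pw$ has no conjugate points. So these solutions exist, are unique, and depend continuously on the parameters. We move the parameters in four stages:
\begin{enumerate}[(i)]
\item increase $\nu_1$ to~$1$;
\item increase $s$ to~$0$;
\item increase $\nu_2$ to~$1$;
\item move $(s,\kappa)$ linearly to $(s_0,0)$.
\end{enumerate}

In the first three stages $w=s+O(\kappa)$ and $w'=O(\kappa)$. In the last stage $w\ge-O(\kappa)$, since $G\ge0$ at an interior minimum. So the arcs miss~$A_b$. Throughout, $G(t,w,0)>0$ for $w\ge s$. By the maximum principle, $w<s$ in the interior and $w'(t_i)<0<w'(t_i+P)$.

The arcs are weakly positive. Indeed $G-f$ equals $-f_0+O(\kappa)>0$ in~(i), equals $\kappa-(1-\nu_2)f_0>0$ in (ii) and~(iii), and equals $\kappa\ge0$ in~(iv).

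Finally, all arcs solve the same second-order equation. If two of them met they would overlap, and an endpoint of one, where $w=s$, would be interior to the other. So the link stays embedded. At the end of (iv) the arcs are the segments $O_i(s_0,s_0)$, as required.

\subsubsection{Count of the surgeries}

Let $\psi$ be obtained from $\phi$ by twisting along both $b$ and~$\Lambda_0$. By Sections \ref{S:Poly} and~\ref{S:Slide}, $\psi$ comes from $\phi_b$ by Goodman--Fried surgeries on $\gamma_1,\dots,\gamma_k$. So $\psi$ is transitive and $\dG(\phi,\psi)\le k+1$.

On the other hand, $b$ can be shrunk to $\gamma$ through the curves $\{z=0,\ w=\mathrm{const}\}$, and these miss~$\Lambda_0$. Thus $\psi$ is obtained from $\phi_\Lambda$ by twisting along an arbitrarily small Goodman curve of~$\gamma$. If $\phi_\Lambda$ were not transitive, a Lyapunov function would give a proper trapping region whose boundary misses~$\gamma$. This region would survive in~$\psi$, which is impossible. So $\phi_\Lambda$ is transitive and $\dG(\phi_\Lambda,\psi)\le1$. This proves Theorem~\ref{T:Three}. \qed

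\section{Barriers and the case of contact flags}\label{S:Barriers}

In this section $F$ is a contact flag whose flow is arbitrary.

\subsection{Barriers}

\begin{definition}
A connected Legendrian annulus $A$ is a \term{barrier} if its interior cuts every orbit into compact segments without conjugate points. We call these segments \term{pieces}. We write $\phi(F,A,n)$ for the flow twisted along~$A$ with order $n$ and width~$1$.
\end{definition}

\begin{lemma}\label{L:Barrier}
Let $A$ be a barrier.
\begin{enumerate}[(i)]
\item There is a defining form with $p>0$ as in the last part of Lemma~\ref{L:Criterion}, with $A_1=A$. Suppose that $B$ is a compact set disjoint from~$A$, and that a given smooth form has $p>0$ on all pieces meeting~$B$. Then the two forms can be taken equal near~$B$.
\item For large $n$, the flow $\phi(F,A,n)$ is Anosov and transitive.
\end{enumerate}
\end{lemma}

\begin{proof}
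(i) Start from a smooth form~$\alpha$. On a piece, the solution of $Lh=1$ that vanishes at both ends is positive inside, since there are no conjugate points. Solve the same problem on the nearby orbit segments, multiply by a transverse cutoff, and extend by zero. This gives a continuous function $h_j\ge0$ with $Lh_j\ge0$ off~$A$. It is smooth except on a compact subset of the interior of~$A$.

Finitely many such functions, built on pieces that meet $\{p\le0\}$, give $\sum Lh_j\ge1$ on a neighbourhood of $\{p\le0\}$, off~$A$. These pieces miss~$B$. For large~$\Gamma$, divide $\alpha$ by $1+\Gamma\sum h_j$ and apply~\eqref{E:Rescale}.

(ii) The flow is Anosov by Lemma~\ref{L:Criterion}. Since $y\ne0$ on the stable and unstable directions, all stable and unstable arcs cross $A$ from one boundary to the other. By the sign of $yy'$, unstable arcs on the incoming side have $d\theta/ds\ge-C$, and stable arcs on the outgoing side have $d\theta/ds\le C$. Here $C$ does not depend on~$n$.

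Seen on the outgoing side, an unstable arc therefore makes at least $n-2C$ turns. For large $n$ it meets every stable arc. Every orbit meets~$A$, so every unstable leaf meets every stable leaf. Hence an attractor and a repeller cannot be disjoint, and the flow is transitive.
\end{proof}

\subsection{Construction of barriers}

An open set $U$ is \term{accessible} if any point of $U$ can be joined to any other by a positive arc in~$U$, or equivalently by a weakly positive path.

In a normal chart around a Legendrian annulus~$A$, the arc $s=g(\theta)$ misses $A$ when $g$ has no critical value in $[-1,1]$. Now $\theta$ is periodic, and $g$ may turn at heights beyond~$\pm1$. So the chart is accessible, with or without $A$ removed. If $A$ is a barrier, every point is joined to this chart along its orbit. Therefore \emph{the complement of a barrier is accessible}.

A compact set $B$ is \term{harmless} if it has a compact neighbourhood that contains no half-orbit and no orbit segment with conjugate points. Annuli are harmless, and so is the empty set.

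\begin{lemma}\label{L:Blinds}
Let $B$ be harmless, with $M\setminus B$ accessible. Then there is a barrier disjoint from~$B$, whose pieces meeting $B$ lie in any prescribed neighbourhood of~$B$. Given two such sets, the two barriers can be chosen disjoint.
\end{lemma}

\begin{proof}
Take a very small open neighbourhood $V$ of~$B$, and then a small $\eps>0$. It suffices to find a Legendrian annulus in $M\setminus B$ whose interior meets every orbit segment of length $\eps$ in $M\setminus V$. Each piece is then either very short or contained in a small neighbourhood of~$B$.

Choose finitely many disjoint normal charts $[-3,3]^2\times[-2\zeta,2\zeta]$ in $M\setminus B$, with $\zeta$ small, such that each of these segments crosses one of them over the square $[-1,1]^2$. This is the usual construction of a complete family of disjoint local sections.

For $j=-1,0,1$, the level $z=j\zeta$ is foliated by the positive lines $s+j\zeta\theta=\mathrm{const}$. Given a small $w>0$, declare a line to be in a \emph{gap} if its constant is within $w/20$ of $w\ZZ$ when $j=-1,0$, or of $w(\ZZ+\frac12)$ when $j=1$. Between the gaps lie \emph{strips}. Since $(s-\zeta\theta)+(s+\zeta\theta)=2s$, no orbit passes through three gaps.

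Keep the strips that pass over the square. Taper each of them down to its core over $1\le|\theta|\le3/2$, through positive arcs; this moves it only $O(w)$ away from its level. Extend the cores to $\theta=\pm2$. Their ends lie in a compact set independent of~$w$, away from the tapered strips.

Join a base point to every initial end, and every final end to the base point, by positive arcs in $M\setminus B$. By compactness, finitely many arcs suffice for all~$w$, up to perturbation near their ends. We may assume that they cross the levels of all charts transversally. For small~$w$, a perturbation of size $O(w)$ moves every crossing to the middle of a gap.

Concatenate these arcs with all the cores, and perturb to get an embedded positive knot. Extend the tapered strips along the rest of the knot by a sufficiently thin Legendrian band. This is the required annulus.

For two sets, choose the two families of charts disjoint from each other. Pass all the connecting arcs through the gaps of both families, and make the two knots disjoint before thickening them.
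\end{proof}

\subsection{Comparison of barriers}

For contact flags $F,F'$ that have barriers, put
\[D(F,F')=\sup_{A,A'}\ \limsup_{n,n'\to\infty}\ \dG\big(\phi(F,A,n),\phi(F',A',n')\big),\]
where $A$ and $A'$ range over all barriers. This quantity is symmetric and satisfies the triangle inequality.

\begin{proposition}\label{P:Compare}
Let $F$ be a contact flag.
\begin{enumerate}[(i)]
\item If $F$ has a barrier, then $D(F,F)\le18$.
\item Let $F$ be joined to $F'$ by a path of contact flags that is constant outside a set~$B$, harmless for all of them. If $M\setminus B$ is accessible, then $D(F,F')\le36$.
\item Let $B$ be a union of $k$ disjoint Legendrian or transverse annuli. Let $F'$ be the twisted flag, the strengths on the transverse annuli being large enough for~\eqref{E:Jump}. If $M\setminus B$ is accessible, then $D(F,F')\le k+40$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Suppose first that $A$ and $A'$ are disjoint, and twist along both with large orders $n,n'$. Apply Lemma~\ref{L:Criterion} with the form that Lemma~\ref{L:Barrier} associates to~$A$. The flow stays Anosov when the width on $A'$ decreases. So it is a horizontal surgery of $\phi(F,A,n)$ on one knot. Symmetrically it is one of $\phi(F,A',n')$. By Theorem~\ref{T:Three}, these two flows are at distance at most~$6$.

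In general $A$ and $A'$ are harmless and have accessible complements. Lemma~\ref{L:Blinds} gives barriers $A_1,A_2$ such that consecutive terms of $A,A_1,A_2,A'$ are disjoint. The distance is thus at most~$18$.

Consequently, a bound obtained for one pair of barriers and all large $n=n'$ gives a bound on $D$ larger by~$36$.

(ii) The annulus built in Lemma~\ref{L:Blinds} is a barrier for every flag of the path. For large $n$ we get a path of Anosov flows, so its ends are at distance~$0$.

(iii) By prescribing two derivatives along $X$ of a rescaling factor, choose $\alpha$ with $\beta(\partial_\theta)=0$ on the transverse annuli and $p>0$ on thin flow boxes around~$B$. Choose a barrier $A$ disjoint from~$B$, whose pieces meeting $B$ lie in these boxes. Take the smoothing boxes thin enough to miss~$A$.

After twisting along~$B$, the orbits in these boxes still carry a nowhere vanishing Jacobi field. It is given by $\partial_\theta$ at a transverse annulus, and by the incoming $\partial_s$ at a Legendrian one. So $A$ is a barrier for~$F'$, and remains one as the widths on $B$ decrease.

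Lemma~\ref{L:Barrier}(i) provides a form to which Lemma~\ref{L:Criterion} applies, for the annuli $A\cup B$. Let $\eps_0$ be a width on $B$ small enough for that lemma. The widths between the given ones and $\eps_0$ form a compact family. So for large $n$, the flow $\phi(F',A,n)$ is orbit equivalent to the one with widths~$\eps_0$. By Lemma~\ref{L:Criterion} it is then equivalent to those with any smaller widths.

It is therefore obtained from $\phi(F,A,n)$ in two stages. The first is a horizontal surgery on the cores of the Legendrian annuli of~$B$.

For the second, consider the plane field $\ker\beta$ in the resulting flow. It is a negative contact structure, since $\beta\wedge\mathcal L_X\beta=-p\,\alpha\wedge\beta$. It lies strictly between the stable and unstable directions. At each twisted Legendrian annulus it jumps in the direction in which it turns, because $\kappa\ge0$ in the proof of Lemma~\ref{L:Criterion}. Smoothing these jumps as in Section~\ref{S:Twists} gives a negative supporting flag. The transverse annuli of $B$ are Legendrian for this flag. So the second stage is also a horizontal surgery.

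By Theorem~\ref{T:Three}, the two stages cost at most $k+4$ orbits together.
\end{proof}

\section{Repairs and the case of elementary steps}\label{S:Repairs}

\subsection{Steps}

\begin{definition}\label{D:Step}
A \term{step} between two flags consists of a compact set $B$ and one of the following:
\begin{itemize}
\item a \emph{rotation}: a path of flags with the same~$X$, with $B=\emptyset$;
\item a \emph{deformation}: a path of flags that is constant outside~$B$;
\item a \emph{surgery}: $B$ is a union of $k$ disjoint Legendrian or transverse annuli, and the second flag is obtained from the first by twists of small width along them.
\end{itemize}
We require that
\begin{enumerate}[(a)]
\item all flags of the step are contact near~$B$, and $B$ is harmless for them;
\item from any point close to $B$ but not in~$B$, one of the two half-orbits moves monotonically away from $B$ until it leaves a fixed neighbourhood of~$B$;
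\item any point of $M\setminus B$ is joined to any other by an arc in $M\setminus B$ that is positively transverse to all plane fields of the step.
\end{enumerate}
For a surgery these conditions concern the first flag.
\end{definition}

A flag is \term{generic} if the function $\omega=\alpha\wedge\beta/\mathrm{area}$, where $|\alpha|=1$, has no common zero with $X\omega$, $X^2\omega$ and~$X^3\omega$. Write $F^\sigma$ for the flag $F$ with its plane rotated about $X$ by an angle~$\sigma$. With the appropriate sense of rotation,
\begin{equation}\label{E:Rotate}
\omega(F^\sigma)=\omega(F)+X\sigma+O(|\sigma|).
\end{equation}
By jet transversality, $F^\sigma$ is generic for an open dense set of functions~$\sigma$.

For a generic flag, \emph{any two points of a connected open set are joined in it by a positively transverse arc}. Indeed $\xi$ is bracket generating, so by Chow's theorem they are joined by a path tangent to~$\xi$. Tilting such paths shows that the points reachable from the first one are dense. The points from which the second one is reachable form a nonempty open set, and the two sets meet.

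\begin{proposition}\label{P:Chain}
Suppose that flags supporting two transitive Anosov flows $\phi,\psi$ are joined by $m$ steps, of which at most one is a surgery, on $k$ annuli. Then $\dG(\phi,\psi)\le k+140(m+2)$.
\end{proposition}

\subsection{Proof of Proposition~\ref{P:Chain}}

For the flag $F_\phi$ supporting~$\phi$, the whole manifold is accessible, because there is a dense orbit. So $F_\phi$ has a barrier~$A_\phi$. By Lemmas \ref{L:Criterion} and~\ref{L:Support} and Theorem~\ref{T:Three},
\begin{equation}\label{E:End}
\dG\big(\phi,\phi(F_\phi,A_\phi,n)\big)\le3\quad\text{for large }n.
\end{equation}
Insert at the beginning of the chain the constant deformation with $B=A_\phi$. Do the same at the end for~$\psi$. There are now $m+2$ steps, with sets~$B_j$. To each of them we attach a transverse annulus~$K_j$.

\subsubsection{Choice of the annuli}

Choose a function $\chi_j\ge0$, with compact support outside~$B_j$, such that $\omega+\chi_j>0$ for all flags of step~$j$. Let $V_j$ be a very small open neighbourhood of~$B_j$, far from this support.

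By (c) and compactness there is $\mu>0$ with the following property. Every point outside $V_j$ is joined to and from a base point by arcs that miss~$B_j$ and make an angle greater than~$\mu$, on the positive side, with all plane fields of the step. Call such arcs \emph{steep}. We take the same $\mu$ for all steps, and then $\eps\ll\mu$.

Choose finitely many disjoint flow boxes outside~$V_j$, with coordinates $(\theta,s,z)$, such that $X=\partial_z$, the field $\partial_\theta$ is steep, and $(\partial_\theta,\partial_s)$ is a positive basis. We require that every orbit segment of length $\eps$ outside $V_j$ cross the central part of a box. We also require the boxes of consecutive steps to be disjoint.

On two levels of each box put strips parallel to~$\partial_\theta$, of width $9w/10$ and period~$w$. Shift one level by~$w/2$, so that every orbit through the central part meets the interior of a strip.

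Now proceed as in Lemma~\ref{L:Blinds}, with steep arcs in place of positive ones. Taper the strips. Connect their cores into one steep knot that misses~$B_j$ and passes through the gaps of the boxes of steps $j-1$, $j$ and~$j+1$. Make consecutive knots disjoint, and thicken the connecting parts to a width $w'\ll w$. This gives annuli $K_j$ whose circles are steep. Consecutive annuli are disjoint, and the distance from $K_j$ to $B_j$ is bounded below independently of~$w$.

\subsubsection{Choice of the contact flags}

Cover the support of $\chi_j$ by flow tubes of length at most~$2\eps$, each ending in the interior of a strip of~$K_j$. Split $\chi_j$ by a partition of unity subordinate to these tubes. Integrate each term along the flow inside its tube, and extend it by zero. The sum is a function $\sigma_j$ such that
\[X\sigma_j=\chi_j\ \text{ off }K_j,\qquad 0\le\sigma_j\le2\eps\max\chi_j .\]
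It vanishes near~$B_j$, and it jumps only on a compact subset of the interior of~$K_j$.

Let $F$ be a flag of step~$j$. By \eqref{E:Rotate}, for small $\eps$ the flag $F^{\sigma_j}$ is a broken contact flag, and $K_j$ is transverse for it. Twist along $K_j$ with width~$1$ and a large order~$n_j$, the same for the whole step. The twisted flag $R_j(F)$ is a smooth contact flag, which we call the \term{repair} of~$F$.

Suppose that $F$ ends step $j$ and starts step $j+1$. The same estimate shows that the flags
\begin{equation}\label{E:Interpolate}
F^{(1-t)\sigma_j+t\sigma_{j+1}},\qquad 0\le t\le1,
\end{equation}
are broken contact flags, for which both $K_j$ and $K_{j+1}$ are transverse. We take the orders so large that \eqref{E:Jump} holds for all of them.

\subsubsection{Accessibility}

\begin{lemma}\label{L:Access}
Take $w$ small, then $w'$ small, then the orders large and the smoothing boxes thin. Let $F$ be the first or the last flag of step~$j$. Then the complement of $B_j$ is accessible for~$R_j(F)$. If $F$ also belongs to step $j\pm1$, so is the complement of~$K_{j\pm1}$. Finally, the complement of the first annulus is accessible for~$F_\phi$, and that of the last annulus for~$F_\psi$.
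\end{lemma}

\begin{proof}
We first show that the annuli can be bypassed at an arbitrarily small cost. Follow an orbit of $F$ for a bounded time, in either direction. Whenever it is about to hit $K_j$ or~$K_{j\pm1}$, slide along a positive arc in a parallel copy of that annulus. Stop just beyond its edge, and resume.

The plane field makes a definite angle with the circles. So a slide has length $O(w)$ along a strip, and $O(w')$ along a thin part. The number of slides along strips is bounded independently of~$w$, since there is at most one for each level crossed. The number of other slides is bounded independently of~$w'$, since the thin parts lie in fixed annuli transverse to the flow. Hence the orbit segment is shadowed, as closely as we wish, by a weakly positive path that misses both annuli.

By~(a), every orbit of $F$ crosses the central part of a box of step $j$ in bounded time. By~(b), from a point outside $B_j$ we can choose the time direction so that the shadowing path also misses~$B_j$. Once next to a level of that box, move parallel to the level along a positive arc, bypassing the thin parts as before. Within a distance $O(w)$ we face a point of $K_j$ of height less than $-\frac12$, and we reach the annulus there along the flow.

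Thus every point is joined to the part $\{s\le-\frac12\}$ of~$K_j$. In the same way every point is reached from the part $\{s\ge\frac12\}$. These paths avoid $B_j$ or~$K_{j\pm1}$, as required.

It remains to join any point of the first part to any point of the second. In the smoothing box, in the incoming coordinates, the slope of the plane field sweeps the interval from $m^-$ to $m^+-\tau'$. So every curve $\theta(s)$ with slope in this interval lifts to a positive arc. Over $|s|\le\frac12$ the length of the interval tends to infinity with~$n_j$. For large $n_j$, every displacement in $\theta$ modulo $1$ is therefore realised.

For $F_\phi$, use the same shadowing paths to reach a normal chart around~$A_\phi$. This chart is accessible and misses the first annulus. The case of $F_\psi$ is identical.
\end{proof}

\subsubsection{Count of the surgeries}

Let step $j$ go from $F$ to~$F'$. Then $R_j(F)$ and $R_j(F')$ are related in the same way as $F$ and~$F'$, but now through contact flags. They have barriers by Lemmas \ref{L:Access} and~\ref{L:Blinds}. By \eqref{E:Gray} and Proposition~\ref{P:Compare}, the quantity $D(R_j(F),R_j(F'))$ is at most $18$ for a rotation, $36$ for a deformation, and $k+40$ for the surgery.

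Let $F$ belong to steps $j$ and $j+1$. Twist $R_j(F)$ along~$K_{j+1}$ with order~$n_{j+1}$, and twist $R_{j+1}(F)$ along~$K_j$ with order~$n_j$. By Lemma~\ref{L:Access} and Proposition~\ref{P:Compare}(iii), each twist costs at most~$41$. The two results have the same vector field and are joined by the twisted path~\eqref{E:Interpolate}. By \eqref{E:Gray} they are isotopic. So $D(R_j(F),R_{j+1}(F))\le82$.

At the beginning of the chain, argue in the same way with one annulus empty and its function $\sigma$ equal to zero. Together with~\eqref{E:End}, this costs $41+3$. The end of the chain costs the same. The total is at most
\[k+40(m+2)+82(m+1)+88\ \le\ k+140(m+2).\qquad\qed\]

\section{Homotopies of framings and the general case}\label{S:General}

\subsection{Cutting a homotopy into boundedly many steps}

\begin{proposition}\label{P:Bounded}
There is a universal $m_0$ such that any two homotopic generic flags, on any 3-manifold, are joined by at most $m_0$ rotations and deformations.
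\end{proposition}

\begin{proof}
Fix a metric, and view flags as frames. We first find a homotopy along which the frame at each point moves at a universally bounded speed. This is a case of the theorem of Calder and Siegel~\cite{CS}, and here is a direct argument.

The two frames differ by a map to $\mathrm{SO}(3)$ that lifts to a map $g\colon M\to S^3$ of degree~$0$. After a small homotopy, $-1$ is a regular value. Push the complement of a tiny ball around $-1$ onto~$1$, along meridians. Then $g$ equals $1$ outside finitely many disjoint balls, and on each of them it is a standard map of degree~$\pm1$. Enclose these balls, in pairs of opposite degrees, in disjoint larger balls. By the disc theorem, the restriction of $g$ to each larger ball is a single model map, up to a diffeomorphism of the source. Use one fixed null-homotopy of the model. Its speed is unaffected by the diffeomorphism.

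It therefore suffices to join two flags $F$ and $F\exp v$, where $|v|\le\delta$ and $\delta$ is a small universal constant.

Take $r$ very small, depending on $F$ and~$v$. Cover $M$ by balls of radius~$r$, using a universal number of colours, so that the concentric $5r$-balls of one colour are disjoint. Take a subordinate partition of unity, with one function $\rho_i$ for each colour and with $r|\nabla\rho_i|$ universally bounded. Consider the paths
\[F_t=F\exp\big((\rho_1+\dots+\rho_{i-1}+t\rho_i)\,v\big),\qquad 0\le t\le1 .\]
The $i$-th path is constant outside the union $B$ of the closed balls of colour~$i$. Rescale a concentric $5r$-ball to radius~$5$. In it, $F_t$ is $O(\delta)$-close in $C^1$ to a constant flag $(\partial_z,\ker d\theta)$.

Let $\sigma$ be $z/100$ times a cutoff that equals $1$ on the balls of radius~$2$ and vanishes outside those of radius~$3$. Replace the path $F_t$ by three paths: the rotation from $F_0$ to~$F_0^\sigma$, the deformation~$F_t^\sigma$, and the rotation from $F_1^\sigma$ to~$F_1$.

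For small $\delta$, the flags $F_t^\sigma$ are contact on the balls of radius~$2$, by~\eqref{E:Rotate}. Their planes turn there by much less than~$\pi$, and the squared distance to the centre is strictly convex along orbits. This gives (a) and~(b) for the deformation.

Now rotate all the flags of the whole chain by one very small function, chosen so that the finitely many ends of the paths become generic. Conditions (a) and (b) persist. For a deformation, (c) holds because the plane field is fixed and generic on the connected set $M\setminus B$. For a rotation, the plane field is fixed and generic outside the closed balls of radius~$3$. One can enter or leave these balls along~$\partial_\theta$, so (c) holds again.

Finally add two rotations that undo this perturbation at the two ends of the chain. The given flags are generic, so by compactness any two points are joined by arcs making a definite angle with their planes. So (c) holds for these two rotations if the perturbation is small enough.
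\end{proof}

\subsection{Proof of Theorem~\ref{T:Main}}

\subsubsection{Finiteness of the topological distance}

By Kaplan's theorem~\cite{Kap}, every spin 3-manifold is obtained from $S^3$ by surgery on a link with even coefficients, the spin structures agreeing on the complement of the link. Take an annulus around a knot in~$S^3$. A framing of $S^3$ can be homotoped to $(\partial_z,\partial_\theta,\pm\partial_s)$ near it exactly when the annulus has odd self-linking number. A twist of order one is then a surgery whose coefficient differs from that number by~$1$. So every spin 3-manifold has a framing at finite distance from a framing of~$S^3$.

Two framings with the same spin structure differ by an element of $\pi_3(\mathrm{SO}(3))=\ZZ$ acting in a ball, and this action commutes with twists. It remains to connect two framings of $S^3$ that differ by a generator, such as the left-invariant and the right-invariant ones.

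On $S^1\times S^2$, let $X=\partial_\varphi+h\,\partial_\theta$. Here $\theta$ is the coordinate on~$S^1$, and $\varphi$ and $h$ are the longitude and the height on~$S^2$. This field is transverse to the annular pages $\varphi=\mathrm{const}$. With the right sign of~$h$, it is positively tangent to their boundary. The section $\partial_\theta$ of $N$ has two zeros of opposite signs on~$S^2$. So $N$ has a nowhere vanishing $\theta$-invariant section, which we may take equal to $\partial_\theta$ near the core of one page.

The two twists of order one along this core give $S^3$ with its two Hopf open books. In each case $X$ is linearly homotopic to the corresponding Hopf field. A framing of $S^3$ is determined up to homotopy by its first vector. So these are the left-invariant and the right-invariant framings, and $\dT$ is finite.

\subsubsection{The two inequalities}

The lower bound is~\eqref{E:Lower}. For the upper bound, put $k=\dT(\phi,\psi)$. Each successive annulus can be isotoped off the previous surgery solid tori. The homotopy that adapts the framing to it can be supported nearby. So the $k$ twists can be performed at once, on a union $B$ of disjoint annuli that are Legendrian or transverse for a flag $F$ homotopic to~$F_\phi$.

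Rotate $F$ by a small function that vanishes on~$B$ and has a large derivative along $X$ there. By \eqref{E:Rotate}, $F$ is now contact near~$B$. Perturb it away from $B$ to make it generic. The twisted flag $F'$ is then generic and homotopic to~$F_\psi$, and passing from $F$ to $F'$ is a surgery step.

By Proposition~\ref{P:Bounded}, the flags $F_\phi$ and $F_\psi$ are joined by at most $2m_0+1$ steps. Proposition~\ref{P:Chain} gives
\[\dG(\phi,\psi)\le k+140\,(2m_0+3).\]

\subsubsection{Density}

Represent a framed manifold by a generic flag, and regard this flag as a constant rotation step. Its repair costs one twist, and the repaired manifold is accessible by Lemma~\ref{L:Access}. By Lemmas \ref{L:Blinds} and~\ref{L:Barrier}, one more twist gives a transitive Anosov flow supported by the twisted flag. This completes the proof of Theorem~\ref{T:Main}. \qed

\subsection{Proof of Corollary~\ref{C:Genus}}

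If $\phi$ is obtained from a suspension by surgery on $k$ orbits, the fibre becomes a genus-one Birkhoff section bounded by these orbits. Conversely, a genus-one section with $k$ boundary orbits becomes a torus fibre after Goodman--Fried surgery on them~\cite{Fri}; see also~\cite{DS,Ts2}. So the least number of boundary orbits is $\dG(\phi,\mathcal S)$, and Theorem~\ref{T:Main} gives the first two statements.

Let $\OO$ be an orbifold with underlying surface~$\Sigma$. The geodesic field $X$ and the field tangent to the fibres frame both $\U\OO$ and~$\U\Sigma$. Up to homotopy these framings do not depend on the metrics. Choose metrics that agree outside $n$ small discs, and that are rotationally symmetric with convex circles on these discs.

Over such a disc, the fibre field is linearly homotopic, transversally to~$X$, to the generator of the lifted rotations. These rotations act freely on the solid torus, both in $\U\OO$ and in~$\U\Sigma$. Each of the two meridians meets their orbits once. So one twist along an invariant annulus turns one solid torus into the other, equivariantly and relative to the boundary. The two fields $X$ then differ by a circle-valued map that is trivial on the boundary, and such a map is null-homotopic relative to the boundary. Thus $\dT(\U\OO,\U\Sigma)\le n$.

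For $g\ge2$, the geodesic flow on $\U\Sigma$ has a genus-one section with $4g+4$ boundary orbits~\cite{Fri,Deh}. So $\dT(\U\Sigma,\mathcal S)\le4g+4$. For $g\le1$ this distance is a finite constant. The last statement follows. \qed

\subsection{Proof of Corollary~\ref{C:Geometry}}

The first statement is the case $\dT=0$ of Theorem~\ref{T:Main}.

Let $\ell_1,\dots,\ell_r$ be distinct primes. One twist along an unknotted annulus with self-linking number~$1$ in a ball adds a framed lens space summand, whose order can be taken to be~$\ell_i$. For $a\in\NN^r$, let $M_a$ be the framed connected sum that has $a_i$ copies of the $i$-th summand. A surgery on a knot changes $\dim H_1(\,\cdot\,;\ZZ/\ell_i)$ by at most one. Therefore
\[\max_i|a_i-b_i|\ \le\ \dT(M_a,M_b)\ \le\ \sum_i|a_i-b_i| .\]
By Theorem~\ref{T:Main}, choosing a transitive Anosov flow within two twists of each $M_a$ embeds $\NN^r$ quasi-isometrically in the Ghys graph. \qed

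\end{document}
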